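\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Pc}{\mathcal P}
\newcommand{\pp}{\mathsf p}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{definition}
\newtheorem{THM}{Theorem}
\newtheorem{ass}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Mostow rigidity for reduced group $C^*$-algebras}
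\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed hyperbolic manifold of dimension at least $4$. We prove that every discrete group with the same reduced $C^*$-algebra as $\Gamma$ is isomorphic to $\Gamma$, and we determine the form of every isomorphism between the algebras. In particular the algebra determines the manifold up to isometry.

These groups do not have property (T). Following an idea of H.~Lee, we use the growth of harmonic cocycles in its place. This gives a \emph{dynamical super-rigidity theorem} for isomorphisms of $C^*$-algebras, from which we reconstruct the group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be the isometry group of the real hyperbolic space $\Hb^n$ and let $\Gamma$ be a torsion-free cocompact lattice in $G$. Equivalently, $\Gamma$ is the fundamental group of a closed hyperbolic $n$-manifold. For a discrete group $\Lambda$, the reduced $C^*$-algebra $C^*_r\Lambda$ and the von Neumann algebra $L\Lambda$ are the norm closure and the weak closure of $\Cb\Lambda$ in the regular representation. A group is \emph{$C^*$-superrigid} if it is isomorphic to every discrete group with the same reduced $C^*$-algebra. Deciding which torsion-free groups have this property is a basic open problem on group $C^*$-algebras. For $\Gamma$, it asks for an operator algebraic form of Mostow's theorem.

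We solve the problem for $\Gamma$ when $n\ge4$. The difficulty is that $\Gamma$ has the Haagerup property, so its algebras admit many deformations.

\subsection{Main rigidity results}
We write $u_g$ and $v_\lambda$ for the canonical unitaries of $\Gamma$ and $\Lambda$.

\subsubsection*{$C^*$-super-rigidity} Nothing is assumed about the second group.

\begin{THM}[$C^*$-super-rigidity]\label{main}
Let $n\ge4$, let $\Lambda$ be a discrete group, and let $\theta:C^*_r\Gamma\to C^*_r\Lambda$ be a $*$-isomorphism. Then there are a group isomorphism $\alpha:\Gamma\to\Lambda$, a character $\chi:\Gamma\to\mathbb T$ and a unitary $w\in L\Lambda$ such that
\[\theta(u_g)=\chi(g)\,w\,v_{\alpha(g)}w^*\qquad(g\in\Gamma).\]
\end{THM}

\subsubsection*{Mostow rigidity} Here is the geometric form of the result.

\begin{THM}[Mostow rigidity]\label{mostow}
Let $X$ and $X'$ be closed hyperbolic manifolds with $\dim X\ge4$. If $C^*_r(\pi_1X)\cong C^*_r(\pi_1X')$, then $X$ and $X'$ are isometric.
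\end{THM}

\begin{rmk} Two hypotheses limit these results.
\begin{enumerate}
\item We do not treat $n=3$. The proof needs the first cohomology of tempered representations to vanish, and this fails in that dimension.
\item We do not claim that $L\Gamma$ determines $\Gamma$. The norm topology is essential in Part 1 of the proof of Theorem \ref{dyn}.
\end{enumerate}
\end{rmk}

Let us recall some earlier work. Pimsner and Voiculescu \cite{PV} distinguished the reduced $C^*$-algebras of free groups by $K$-theory. Cowling and Haagerup \cite{CH} recovered $m$ from the algebras of a lattice in $\mathrm{Sp}(m,1)$, but their invariant equals $1$ for all real hyperbolic lattices. Eckhardt and Raum \cite{ER} proved $C^*$-super-rigidity for finitely generated torsion-free $2$-step nilpotent groups. Non-amenable examples came from the rigidity theory of von Neumann algebras begun by Ioana, Popa and Vaes \cite{IPV}. They include amalgamated products \cite{CI} and wreath-like products with property (T) \cite{CIOS}. The recent preprint \cite{OA} establishes rigidity of the von Neumann algebras of lattices with property (T), including the quaternionic and Cayley hyperbolic ones.

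These non-amenable super-rigidity theorems concern groups with property (T) or with large commuting subgroups, and $\Gamma$ has neither. To our knowledge, it was not known that $C^*_r\Gamma$ determines even the dimension or the volume of the manifold. The closest results for $\Gamma$ concern integrable measure equivalence. They are due to Shalom \cite{Sh1}, who compared first cohomology with the decay of matrix coefficients, and to Bader, Furman and Sauer \cite{BFS}.

\subsection{Dynamical super-rigidity}
Our starting point is Lee's work \cite{Lee} on actions of higher rank lattices with rank one factors. Without property (T), a cocycle into a Hilbert space need not be bounded. Lee observes that it is enough to know how fast it grows. Harmonic cocycles of rank one groups grow like the square root of the distance, and from this he obtains a super-rigidity theorem for Lyapunov exponents which suffices for his applications.

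We follow the same plan, with an isomorphism of algebras in place of a measurable cocycle. Lee uses the growth law as an upper bound. We differentiate it and get a lower bound.

\subsubsection*{Setting} The following is in force through Section \ref{sec:rigid}.

\begin{ass}\label{std}
We have $n\ge4$ and $d=n-1$. An isomorphism identifies $A=C^*_r\Gamma$ with $C^*_r\Lambda$.
\end{ass}

The algebra $A$ has a unique tracial state $\tau$ (Theorem \ref{facts}). Hence $M=L\Gamma=L\Lambda$, and $(u_g)$ and $(v_\lambda)$ are two orthonormal bases of $L^2M$.

\subsubsection*{Lengths} Fix $o\in\Hb^n$, and put $|g|=\dist(o,go)$ and $\Gamma_r=\{g\in\Gamma:|g|\le r\}$. Passing from the first basis to the second and back gives a doubly stochastic matrix
\[\pp(g,h)=\sum_{\lambda\in\Lambda}|\ip{u_g}{v_\lambda}|^2\,|\ip{v_\lambda}{u_h}|^2\qquad(g,h\in\Gamma).\]
A priori this could increase lengths by an arbitrary amount. We show that, with definite probability, it keeps every ball in place.

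\begin{THM}[Theorem \ref{dyn}(a)]\label{simple}
Under Assumption \ref{std}, there is $c>0$ such that $\sum_{g,h\in\Gamma_r}\pp(g,h)\ge c\,\#\Gamma_r$ for all $r\ge0$.
\end{THM}

The full version, Theorem \ref{dyn}, also produces unitary intertwiners for the complementary series of $G$.

\subsection{Outline of the paper}
Section \ref{sec:pre} contains preliminaries. In Section \ref{sec:growth} we turn the growth of harmonic cocycles into a lower bound for matrix coefficients. In Section \ref{sec:dyn} we construct such a cocycle from the comultiplication of $\Lambda$ and prove dynamical super-rigidity. Studying an unknown group through its comultiplication is the method of \cite{IPV}.

The intertwiners of Section \ref{sec:dyn} behave like a M\"obius transformation with operator entries. In Section \ref{sec:rigid} we show that the entries commute, and Theorem \ref{main} follows. That step is analogous to Goswami's theorem \cite{Go} that connected manifolds have no quantum symmetry, although the proof is different. Section \ref{sec:other} contains Theorem \ref{mostow} and a description of automorphisms.

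\section{Preliminaries}\label{sec:pre}
The letters $c,C$ denote positive constants that may change from line to line. We fix a free ultrafilter $\omega$ on $\mathbb N$ and write $\Kc^\omega$ for the ultrapower of a Hilbert space $\Kc$.

\subsection{Hyperbolic space}
We use the ball model centred at $o$, with boundary sphere $S$ and round measure $dx$. Let $\Dc$ be the Dirichlet domain of $\Gamma$ at $o$, and $R_0$ its radius. We have $\#\Gamma_r\asymp e^{dr}$. A tile $g\Dc$ covers a proportion at most $Ce^{-dr}$ of any sphere of radius $r$.

Let $P(z,x)=(1-|z|^2)/|z-x|^2$. The conformal factor of $g\in G$ on $S$ is $g'(x)=P(g^{-1}o,x)$, and
\begin{equation}\label{mv}|gx-gy|^2=g'(x)g'(y)|x-y|^2.\end{equation}
For $0<s<d/2$ the spherical function $\phi_s$ satisfies
\begin{equation}\label{sph}\phi_s(z)=\int_SP(z,x)^sdx=\int_SP(z,x)^{d-s}dx\asymp e^{-s\dist(o,z)}.\end{equation}
Let $g^\pm\in S$ be the radial projections of $g^{\pm1}o$, chosen arbitrarily for $g=e$. The pairs $(g^+,g^-)$ with $g\in\Gamma_r$ equidistribute in $S\times S$, and $e^{-dr}\#\Gamma_r$ converges \cite[Th\'eor\`eme 4.1.1]{Ro}. Summation by parts gives $\kappa>0$ with
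\begin{equation}\label{equi}
\frac1T\sum_{g\in\Gamma_T}e^{-d|g|}\delta_{(g^+,g^-)}\longrightarrow\kappa\,dx\,dy\quad\text{weakly as }T\to\infty.
\end{equation}

\subsection{Unitary representations and decay}
A unitary representation of a discrete group is \emph{tempered} if it is weakly contained in the regular one. By Fell absorption, a tensor product with a tempered representation is tempered.

\begin{defn}
Let $0<s<d/2$. A unitary representation $\rho$ of $\Gamma$ \emph{has decay $s$} if there is $C$ such that, for all $r\ge0$ and all vectors $\xi,\eta$,
\begin{equation}\label{decay}\sum_{g\in\Gamma_r}|\ip{\rho(g)\xi}{\eta}|\le Ce^{(d-s)r}\|\xi\|\|\eta\|.\end{equation}
Equivalently, $\|\rho(a)\|\le Ce^{(d-s)r}\sup|a|$ for all $a\in\Cb\Gamma$ supported in $\Gamma_r$.
\end{defn}

The next argument is that of Cowling, Haagerup and Howe \cite{CHH}.

\begin{lem}\label{chh}
If \eqref{decay} holds for $\xi,\eta$ in a total set, with $C$ depending on $\xi,\eta$, then $\rho$ has decay $s$. Tempered representations have decay $s$ for every $s<d/2$.
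\end{lem}
\begin{proof}
Let $\xi$ lie in the span of the total set, and define $\psi=|\ip{\rho(g)\xi}{\xi}|$ on the tile $g\Dc$. The spherical averages of $\psi$ about $o$ are at most $C_\xi\phi_s$. Let $Kf(z)$ be the integral of $f$ over the ball of radius $r+2R_0$ about $z$. Then $K$ commutes with rotations, and $\phi_s$ is an eigenfunction of $K$ with eigenvalue at most $Ce^{(d-s)r}$. If $|a|\le1_{\Gamma_r}$, replacing orbit points by their tiles gives
\[\ip{\rho(a^*a)^k\xi}{\xi}\le\operatorname{vol}(\Dc)^{-2k}(K^{2k}\psi)(o)\le C_\xi\big(Ce^{(d-s)r}\big)^{2k},\]
where $C$ does not depend on $\xi,k,r$. The spectral theorem and density give $\|\rho(a)\|\le Ce^{(d-s)r}$. This applies to the regular representation, and the norm bound passes to tempered ones.
\end{proof}

\subsection{Complementary series}
Put $U_t(g)f(x)=P(go,x)^tf(g^{-1}x)$. Integration over $S$ pairs $U_t$ invariantly with $U_{d-t}$. For $0<s<d/2$ and $f,f'\in C(S)$ let
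\[I_sf(x)=\int_S\frac{f(y)}{|x-y|^{2s}}\,dy,\qquad\ip{f}{f'}_s=\int_SI_sf\cdot\overline{f'}.\]
By \eqref{mv}, $I_sU_{d-s}(g)=U_s(g)I_s$. The form is positive definite, so $U_{d-s}$ extends to a unitary representation $\pi_s$ on the completion $\Hc_s$ of $C(S)$. As $|g|\to\infty$, dominated convergence gives, for $F,f\in C(S)$,
\begin{equation}\label{asym}\int_SU_s(g)F\cdot f=4^se^{-s|g|}\big(F(g^-)\,I_sf(g^+)+o(1)\big).\end{equation}
In particular
\begin{equation}\label{coef}\ip{\pi_s(g)f}{f'}_s=4^se^{-s|g|}\big(I_sf(g^-)\overline{I_sf'(g^+)}+o(1)\big).\end{equation}
Also $\ip{\pi_s(g)1}{1}_s$ is a positive multiple of $\phi_s(go)$.

At one end of the series is the tempered representation $\pi_{d/2}=U_{d/2}$ on $L^2(S)$. At the other end we set $\pi_0=1\oplus\pi_D$. Here $\pi_D$ is $U_d$ on functions of mean zero, with inner product $-\iint f(x)\overline{f'(y)}\log|x-y|$. It is the representation with nonzero first cohomology in Delorme's classification \cite{De}. The following facts are classical.

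\begin{lem}\label{series}
\begin{enumerate}
\item[(a)] For spherical harmonics $f,f'$ of positive degree, $\ip{\pi_D(g)f}{f'}=O(e^{-|g|})$.
\item[(b)] The $\pi_s$, $0\le s\le d/2$, can be realized on $L^2(S)$, commuting with complex conjugation, so that for each $g$ we have $\lim_{s\to0}\|\pi_s(g)-\pi_0(g)\|=0$ and $\pi_0(g)-\pi_{d/2}(g)$ is compact.
\end{enumerate}
\end{lem}
\begin{proof}
Each of our inner products is a multiple $\gamma_k$ of the $L^2$ inner product on the space $\mathcal Y_k$ of spherical harmonics of degree $k$.

(a) The coefficient is a multiple of $\int f(x)\overline{f'(gx)}dx$. Since $\int f=0$, it is at most $C\iint|gx-gy|\le C\phi_{1/2}(go)^2$, by \eqref{mv}.

(b) Write multiplication by $x_1$ as $x^++x^-$, where $x^\pm\mathcal Y_k\subset\mathcal Y_{k\pm1}$. In $U_{d-s}$, the generator of the translations along the first axis is
\[f\mapsto-\nabla x_1\cdot\nabla f+(d-s)x_1f=(k+d-s)x^+f-(k-1+s)x^-f\qquad(f\in\mathcal Y_k).\]
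Skew-symmetry forces $\gamma_{k+1}(k+d-s)=\gamma_k(k+s)$. After rescaling each $\mathcal Y_k$, all the $\pi_s$ act on $L^2(S)$ and agree on rotations. The generator becomes $X_s=x^+a_s-a_sx^-$, where $a_s=\sqrt{(k+s)(k+d-s)}$ on $\mathcal Y_k$. This also holds for $s=0$, and the polynomials form a core. Now $\|a_s-a_0\|\le\sqrt{sd}$ and $a_0-a_{d/2}$ is compact. Duhamel's formula and the Cartan decomposition give the claim.
\end{proof}

We also need the commutative model of the series (compare \cite{GV}). Let
\[k_z(p)=|p|^{2z-d},\qquad c(z)=\frac{\mathbf\Gamma(d/2-z)}{4^z\pi^{d/2}\mathbf\Gamma(z)},\qquad\nu_z=c(z)k_z\qquad(p\in\Rb^d),\]
where $\mathbf\Gamma$ is Euler's function and $0<\operatorname{Re}z<d/2$. The Fourier transform of $\nu_z$ is $|\cdot|^{-2z}$, and $\nu_s*\nu_t=\nu_{s+t}$ if $s+t<d/2$ \cite[V.1]{St}. Stereographic projection, with weight $d-s$, followed by the Fourier transform identifies $\Hc_s$ with $L^2(\Rb^d,\nu_s)$. So for $s+t<d/2$ there is an isometry
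\[\iota_{s,t}:\Hc_{s+t}\to\Hc_s\otimes\Hc_t,\qquad(\iota_{s,t}f)(p_1,p_2)=f(p_1+p_2).\]
On the sphere, Fourier inversion gives $\ip{\iota_{s,t}f}{f_1\otimes f_2}=\int_Sf\cdot\overline{I_sf_1\,I_tf_2}$. This holds first for smooth functions vanishing near the pole, and then for continuous functions by bounded approximation. The right side is $G$-invariant, so $\iota_{s,t}$ is an intertwiner.

\subsection{Poincar\'e series}
If $\rho$ has decay $s$ and $f\in C(S)$, define the weak operator limit
\[\Pc^\rho_s(f)=\lim_{T\to\omega}\frac1T\sum_{g\in\Gamma_T}e^{-(d-s)|g|}f(g^+)\rho(g).\]
Each shell of width one contributes an operator of norm at most $C\|f\|_\infty/T$, so the limit exists. Such averages were used by Bader and Muchnik \cite{BM}. The irreducibility in (b) below is due to Cowling and Steger \cite{CSt}.

\begin{lem}\label{poin}
\begin{enumerate}
\item[(a)] $\rho(h)\Pc^\rho_s(f)=\Pc^\rho_s(\pi_s(h)f)$ for $h\in\Gamma$.
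\item[(b)] The restriction of $\pi_s$ to $\Gamma$ is irreducible and not tempered.
\item[(c)] If $s=s_1+s_2<d/2$, every $\Gamma$-intertwiner $\pi_s\to\pi_{s_1}\otimes\pi_{s_2}$ is a multiple of $\iota_{s_1,s_2}$.
\end{enumerate}
\end{lem}
\begin{proof}
As $|g|\to\infty$, we have $e^{|g|-|h^{-1}g|}-P(ho,g^+)\to0$ and $(h^{-1}g)^+-h^{-1}g^+\to0$. The sets $h\Gamma_T$ and $\Gamma_T$ differ in boundedly many shells. This gives (a).

Let $(\rho,\iota)$ be $(\pi_s,\mathrm{id})$ or $(\pi_{s_1}\otimes\pi_{s_2},\iota_{s_1,s_2})$. By \eqref{coef} and Lemma \ref{chh}, $\rho$ has decay $s$. By \eqref{coef} and \eqref{equi},
\[\Pc^\rho_s(f)\xi=4^s\kappa\ip{\xi}{\iota1}\,\iota f.\]
An intertwiner $Z:\pi_s\to\rho$ satisfies $Z\Pc^{\pi_s}_s(f)1=\Pc^\rho_s(f)Z1$, so it is a multiple of $\iota$. Finally, $\Pc_s$ vanishes in tempered representations, since they have decay larger than $s$.
\end{proof}

\subsection{Group algebras and bimodules}
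The nontrivial conjugacy classes of $\Gamma$ are infinite, so $M$ is a $\mathrm{II}_1$ factor. We quote the following results.

\begin{theorem}\label{facts}
\begin{enumerate}
\item[(a)] $C^*_r\Gamma$ has a unique tracial state \cite{Ha} and no projections other than $0$ and $1$ \cite{MY,Pu}.
\item[(b)] The left-right action of $\Gamma\times\Gamma$ on $\ell^\infty\Gamma/c_0\Gamma$ is amenable \cite[\S5.3]{BO}. Hence the full and reduced crossed products agree and are nuclear.
\item[(c)] The normalizer of a diffuse abelian von Neumann subalgebra of $L\Gamma$ generates an amenable von Neumann algebra \cite{CS}.
\item[(d)] If $L\Gamma=L\Lambda$ and $\inf_g\max_\lambda|\ip{u_g}{v_\lambda}|>0$, then $u_g=\chi(g)wv_{\alpha(g)}w^*$ for an isomorphism $\alpha$, a character $\chi$ and a unitary $w\in L\Lambda$ \cite[Theorem 3.1]{IPV}.
\end{enumerate}
\end{theorem}

A \emph{bimodule} is a Hilbert space with commuting unital representations of $A$ and $A^{\rm op}$. It carries representations of $\Gamma\times\Gamma$ and of $\Lambda\times\Lambda$, with the same commutant. One is tempered if and only if the other is, since both conditions mean continuity on $A\otimes_{\min}A^{\rm op}$.

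Let $L$ be $\Gamma$ or $\Lambda$. For a representation $\pi$ of $L$, let $\pi\boxtimes1$ be its pullback by the first projection of $L\times L$. For every bimodule $\sigma$,
\begin{equation}\label{fell}\pi\text{ tempered}\quad\Longrightarrow\quad\sigma\otimes(\pi\boxtimes1)\text{ tempered}.\end{equation}
Indeed, when $\pi$ is regular, this representation is induced from the tempered representation $\sigma|_{\{e\}\times L}$.

The next lemma is a form of the Akemann--Ostrand property, used as in \cite{Oz}.

\begin{lem}\label{ao}
Let $L$ be $\Gamma$ or $\Lambda$.
\begin{enumerate}
\item[(a)] For a representation of $L\times L$ on $\Kc$, the orthogonal complement of $L^2M\otimes\Kc^\omega$ in $(L^2M\otimes\Kc)^\omega$ is tempered.
\item[(b)] Nontrivial elements of $L$ have amenable centralizers. Thus conjugation on $\ell^2(L\setminus\{e\})$ is tempered.
\end{enumerate}
\end{lem}
\begin{proof}
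(a) The compact operators of $L^2M$ vanish on this complement. So it carries commuting representations of the Calkin algebra and of $B(\Kc)$. By Theorem \ref{facts}(b), the left and right actions map $A\otimes_{\min}A^{\rm op}$ into a nuclear subalgebra $\mathcal E$ of the Calkin algebra. By nuclearity, $\mathcal E\otimes_{\min}B(\Kc)$ acts on the complement. Now apply Fell absorption.

(b) By Theorem \ref{facts}(a), $L$ is torsion-free. If $l\ne e$, the sequence $(\delta_{l^k})_k$ defines a unit vector of $(L^2M)^\omega\ominus L^2M$ fixed under conjugation by the centralizer of $l$. By (a), the trivial representation of that centralizer is tempered.
\end{proof}

\section{Growth of harmonic cocycles}\label{sec:growth}
The following theorem is our substitute for property (T). The growth law in Step 2 is the one used in \cite[\S3]{Lee}; see also \cite{BHV,Sh1}.

\begin{theorem}\label{growth}
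Let $\rho$ be a representation of $\Gamma$ on $\Kc$ with decay $1$, and suppose $H^1(\Gamma,\rho)\ne0$. Then every total subset of $\Kc$ contains finitely many vectors $\xi_i$ such that, for some $c>0$ and all large $r$,
\[\sum_{i,j}\sum_{g\in\Gamma_r}|\ip{\rho(g)\xi_i}{\xi_j}|\ge ce^{(d-1)r}.\]
In particular $H^1(\Gamma,\rho)=0$ for tempered $\rho$.
\end{theorem}

\begin{proof}
\underline{\textbf{Step 1.}} Choose a cocycle that is not a coboundary, and a smooth map $\Hb^n\to\Kc$ equivariant for the associated affine action. By \eqref{decay}, $\rho$ has no almost invariant vectors. The Poincar\'e inequality then shows that the Laplacian is invertible on $L^2$ sections of the flat bundle over $\Gamma\backslash\Hb^n$. Adding a suitable section, we obtain an equivariant harmonic map $F:\Hb^n\to\Kc$. It is not constant.

\underline{\textbf{Step 2.}} The function
\[\Psi(z,z')=\int_{\Gamma\backslash G}\|F(hz)-F(hz')\|^2dh\]
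is $G$-invariant, so $\Psi=\psi(\dist(z,z'))$. As $F$ is harmonic, the Laplacian of $\Psi$ in $z'$ is the constant $E=2\int\|dF_{ho}\|^2dh>0$. Thus $\psi''+d\coth(r)\psi'=E$, and
\[\psi'(r)=\frac{E}{\sinh^dr}\int_0^r\sinh^dt\,dt\longrightarrow\frac Ed.\]

\underline{\textbf{Step 3.}} Take $z,z'$ at distance $r\ge1$. Let $e,e'$ be unit tangent vectors at these points, perpendicular to the segment and parallel along it. In these directions the distance has zero first derivatives and mixed derivative $-1/\sinh r$. Differentiating $\Psi$ gives
\[\operatorname{Re}\int_{\Gamma\backslash G}\ip{dF(he')}{dF(he)}\,dh=\frac{\psi'(r)}{2\sinh r}\ge ce^{-r}.\]
Choose representatives $h$ with $hz\in\Dc$. The set of $h$ with $hz'\in g\Dc$ has measure at most $Ce^{-dr}$, and it is empty unless $|g|\le r+2R_0$. On this set the integrand is a mixed derivative, over $\Dc\times\Dc$, of $\ip{\rho(g)F(y)}{F(y')}$. That function is harmonic in each variable. So its mixed derivatives there are bounded by a constant times its $L^1$ norm on $B\times B$, where $B$ is the closed ball of radius $R_0+1$ about $o$. Therefore, for large $r$,
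\[\iint_{B\times B}\sum_{g\in\Gamma_r}|\ip{\rho(g)F(y)}{F(y')}|\,dy\,dy'\ge ce^{(d-1)r}.\]

The set $F(B)$ is compact, so it lies within $\varepsilon$ of the span of finitely many vectors $\xi_i$ of the total set. By \eqref{decay}, projecting $F$ to this span changes the left side by at most $C\varepsilon e^{(d-1)r}$. Taking $\varepsilon$ small proves the first assertion. The second follows from Lemma \ref{chh}, since $d/2>1$.
\end{proof}

\section{Dynamical super-rigidity}\label{sec:dyn}
Let $N=M\vt M$, with trace also written $\tau$. Let $\Theta:M\to N$ be the comultiplication $\Theta(v_\lambda)=v_\lambda\otimes v_\lambda$, and put
\[w_g=\Theta(u_g)\in A\otimes_{\min}A.\]
If we expand $w_g=\sum_hu_h\otimes w_g(h)$, then $\|w_g(h)\|_2^2=\pp(g,h)$.

Let $\pi$ be a representation of $\Gamma$ on $\Hc_\pi$, and let $e_h$ be the projection of $L^2M$ onto $\Cb u_h$. On $\Kc_\pi=L^2N\otimes\Hc_\pi$ define the unitary $\Pi_\pi=\sum_he_h\otimes1\otimes\pi(h)$. The formula $\delta_\pi(a)=\Pi_\pi(a\otimes1)\Pi_\pi^*$ defines a homomorphism $N\to N\vt B(\Hc_\pi)$ with
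\[\delta_\pi(u_h\otimes y)=u_h\otimes y\otimes\pi(h).\]

\begin{theorem}[Dynamical super-rigidity]\label{dyn}
Under Assumption \ref{std} the following hold.
\begin{enumerate}
\item[(a)] There is $c>0$ with $\sum_{g,h\in\Gamma_r}\pp(g,h)\ge ce^{dr}$ for all $r\ge0$.
\item[(b)] For each $0<s<d/2$ there is a unitary $W_s\in N\vt B(\Hc_s)$ such that
\[\delta_{\pi_s}(w_g)=W_s\,(w_g\otimes\pi_s(g))\,W_s^*\qquad(g\in\Gamma).\]
\end{enumerate}
\end{theorem}

We first introduce the representations used in the proof. The algebra $N$ acts on $\Kc_\pi$ by right multiplication on $L^2N$. We make $\Kc_\pi$ a bimodule by $a\cdot\xi\cdot a'=\delta_\pi(\Theta(a))\xi\,\Theta(a')$, and let $\Gamma$ act by
\[\widehat\pi(g)\xi=\delta_\pi(w_g)\,\xi\,w_g^*.\]
Let $\Bc_\pi$ be the bimodule given by the representation $L^2M\otimes(\pi\boxtimes1)$ of $\Gamma\times\Gamma$. Then
\begin{equation}\label{double}\Kc_\pi=\Bc_\pi\otimes L^2M\quad\text{as a representation of }\Lambda\times\Lambda.\end{equation}

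\begin{lem}\label{hat}
\begin{enumerate}
\item[(a)] The representation $g\mapsto\Ad w_g$ on $L^2N\ominus\Cb$ is tempered.
\item[(b)] $\widehat\pi_s$ has decay $s$ for $0<s<d/2$, and $\widehat\pi_D$ has decay $1$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The group $\Lambda\times\Lambda$ permutes the basis $v_\lambda\otimes v_\mu$ of $L^2N$. For $\lambda\ne\mu$ the stabilizers are amenable, by Lemma \ref{ao}(b). So the bimodule $L^2N$ is the sum of $L^2M$ and a tempered bimodule. Restrict to the diagonal copy of $\Gamma$ and use Lemma \ref{ao}(b) again.

(b) Put $\ell_s(g)^2=\sum_h\pp(g,h)e^{-2s|h|}$. As $\pp$ is doubly stochastic and $2s<d$,
\begin{equation}\label{upper}
\sum_{g\in\Gamma_r}\ell_s(g)^2\le\sum_{h\in\Gamma_r}e^{-2s|h|}+e^{-2sr}\#\Gamma_r\le Ce^{(d-2s)r}.
\end{equation}
For $\eta\in\Hc_\pi$ define $E_\eta:\Kc_\pi\to L^2N$ by $E_\eta(a\otimes\xi)=\ip{\xi}{\eta}a$. For $a\in N$,
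\[E_\eta\widehat\pi(g)(a\otimes\xi)=\Big(\sum_h\ip{\pi(h)\xi}{\eta}\,u_h\otimes w_g(h)\Big)aw_g^*.\]
So if $\ip{\pi(h)\xi}{\eta}=O(e^{-s|h|})$, then
\begin{equation}\label{slice}\|E_\eta\widehat\pi(g)(a\otimes\xi)\|_2\le C\ell_s(g).\end{equation}
By \eqref{coef} and Lemma \ref{series}(a) this applies on total sets. Conclude with \eqref{upper}, Cauchy--Schwarz and Lemma \ref{chh}.
\end{proof}

The proof of Theorem \ref{dyn} has two parts.
\begin{enumerate}
\item[\textbf{Part 1.}] We show that $H^1(\Gamma,\widehat\pi_D)\ne0$ and deduce (a).
\item[\textbf{Part 2.}] We construct $W_s$ from a Poincar\'e series, which is nonzero by (a).
\end{enumerate}

\begin{proof}[Proof of \textbf{Part 1}]
Realize the $\pi_s$ on $\Hc=L^2(S)$ as in Lemma \ref{series}(b). Write $\Bc=\Bc_{\pi_0}$ and $\Kc=\Kc_{\pi_0}$.

\underline{\textbf{Step 1.}} Compact operators vanish on $\Hc^\omega\ominus\Hc$. There $\pi_0$ agrees with $\pi_{d/2}$, so it is tempered. By \eqref{fell} and Lemma \ref{ao}(a) for $\Gamma$, the bimodule $\Bc^\omega\ominus\Bc$ is tempered. By \eqref{double} and Lemma \ref{ao}(a) for $\Lambda$, so is $\Kc^\omega\ominus\Kc$. Together with Lemma \ref{hat}(a), this gives
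\begin{equation}\label{ultra}\widehat\pi_0^{\,\omega}=\Cb\zeta_0\oplus\widehat\pi_D\oplus(\text{tempered}),\end{equation}
where $\zeta_0\in\Kc$ is an invariant unit vector.

\underline{\textbf{Step 2.}} We now rescale almost invariant vectors, as in \cite{Sh2}. Since $w_g\in A\otimes_{\min}A$, Lemma \ref{series}(b) gives $\widehat\pi_s(g)\to\widehat\pi_0(g)$ \emph{in norm} as $s\to0$. Fix a finite symmetric generating set $\Omega$ of $\Gamma$, and put
\[D_s=\sum_{g\in\Omega}(1-\widehat\pi_s(g))^*(1-\widehat\pi_s(g))=2\sum_{g\in\Omega}(1-\widehat\pi_s(g)).\]
By Lemma \ref{hat}, $0$ is a simple isolated eigenvalue of $D_0$. So for small $s>0$, $D_s$ has a simple eigenvalue $\varepsilon_s^2\to0$, with unit eigenvector $\zeta_s\to\zeta_0$. We have $\varepsilon_s>0$ because $\widehat\pi_s$ has no nonzero invariant vector.

The antiunitary involution $u_h\otimes y\otimes\xi\mapsto u_h^*\otimes y^*\otimes\pi_s(h)^{-1}\bar\xi$ exchanges $\delta_{\pi_s}(a)$ with right multiplication by $a^*$. It therefore commutes with $\widehat\pi_s$ and preserves the line $\Cb\zeta_s$. It follows that $\ip{\widehat\pi_s(g)\zeta_s}{\zeta_s}$ is real. The cocycles $b_s(g)=(\widehat\pi_s(g)\zeta_s-\zeta_s)/\varepsilon_s$ thus satisfy
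\[\sum_{g\in\Omega}\|b_s(g)\|^2=1,\qquad\sum_{g\in\Omega}b_s(g)=-\tfrac12\varepsilon_s\zeta_s,\qquad\ip{b_s(g)}{\zeta_s}=-\tfrac12\varepsilon_s\|b_s(g)\|^2.\]
By norm convergence, $b=(b_{1/k})_k$ is a cocycle for $\widehat\pi_0^{\,\omega}$. It is nonzero, it is orthogonal to $\zeta_0$, and $\sum_\Omega b(g)=0$. If it were the coboundary of $\xi$, we would have $\sum_\Omega\|b(g)\|^2=-2\operatorname{Re}\ip{\sum_\Omega b(g)}{\xi}=0$. So \eqref{ultra} and the last assertion of Theorem \ref{growth} give $H^1(\Gamma,\widehat\pi_D)\ne0$.

\underline{\textbf{Step 3.}} Theorem \ref{growth} and \eqref{slice} now give $\sum_{g\in\Gamma_r}\ell_1(g)\ge ce^{(d-1)r}$ for large $r$. By Cauchy--Schwarz,
\[\sum_{g\in\Gamma_r}\sum_h\pp(g,h)e^{-2|h|}\ge ce^{(d-2)r}.\]
The terms with $|h|\le r-R$ contribute at most $Ce^{(d-2)(r-R)}$. Those with $|h|>r+R$ contribute at most $Ce^{(d-2)r-2R}$. Since $d>2$, a large fixed $R$ makes both less than a quarter of the right side. The remaining terms give $\sum_{g,h\in\Gamma_{r+R}}\pp(g,h)\ge c'e^{dr}$. This proves (a) for large $r$, and $\pp(e,e)=1$ covers the rest.
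\end{proof}

\begin{proof}[Proof of \textbf{Part 2}]
Fix $s$, return to the model $\Hc_s$, and put $\rho=\widehat\pi_s$ and $\xi_0=1\otimes1$. For $f\in C(S)$ let $Jf=\Pc_s^\rho(f)\xi_0$. By Lemma \ref{poin}(a), $\rho(g)J=J\pi_s(g)$.

\underline{\textbf{Step 1.}} We have $\ip{\rho(g)\xi_0}{\xi_0}=c\sum_h\pp(g,h)\phi_s(ho)\ge0$. Statement (a) remains true, with half the constant, if we discard the $g\in\Gamma_{r-R}$ for a large fixed $R$. Hence each shell $r-R<|g|\le r$ contributes at least a fixed positive amount to $\sum_ge^{-(d-s)|g|}\ip{\rho(g)\xi_0}{\xi_0}$. So $\ip{J1}{\xi_0}>0$.

\underline{\textbf{Step 2.}} Let $\mu$ be the weak $\omega$-limit of $\frac1T\sum_{\Gamma_T}e^{-(d-s)|g|}\ell_s(g)\delta_{g^+}$. By Cauchy--Schwarz, \eqref{upper} and \eqref{equi}, $\int|f|d\mu\le C\|f\|_{L^2(S)}$. So $\mu$ is absolutely continuous. By \eqref{slice}, $\|E_1Jf\|_2\le C\int|f|d\mu$. Hilbert spaces have the Radon--Nikodym property, so there is $F\in L^1(S,L^2N)$ with $E_1Jf=\int fF$. Note that $\tau(\int F)=\ip{J1}{\xi_0}$.

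We claim that, for $a\in N$ and $f,f'\in C(S)$,
\begin{equation}\label{isom}\ip{(Jf)a}{Jf'}=4^s\kappa\,\tau\Big(\int F\Big)\,\tau(a)\,\ip{f}{f'}_s.\end{equation}
Since $\rho(g)^{-1}((Jf)a)=J(\pi_s(g^{-1})f)\,w_g^*aw_g$, the left side equals
\[\lim_{T\to\omega}\frac1T\sum_{g\in\Gamma_T}e^{-(d-s)|g|}\overline{f'(g^+)}\int_SU_{d-s}(g^{-1})f(y)\;\tau\big(F(y)w_g^*aw_g\big)\,dy.\]
Comparison with an integral and \eqref{sph} give $\sum_{\Gamma_r}P(g^{-1}o,y)^{d-s}\le Ce^{(d-s)r}$, uniformly in $y$. So this expression is continuous in $F\in L^1(S,L^2N)$. It suffices to evaluate it for $F=F_0a_0$, with $F_0\in C(S)$ and $a_0\in N$. By \eqref{asym} the integral is then
\[4^se^{-s|g|}\big(F_0(g^-)I_sf(g^+)+o(1)\big)\,\tau(a_0w_g^*aw_g).\]
By Lemma \ref{hat}(a), the last factor is $\tau(a_0)\tau(a)$ plus a tempered matrix coefficient. The latter contributes nothing to the limit, by Lemma \ref{chh}. Now \eqref{equi} gives \eqref{isom}.

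By \eqref{isom} and Step 1, a multiple of $a\otimes f\mapsto(Jf)a$ extends to an isometry $W_s$ of $\Kc_{\pi_s}$. It commutes with the right action of $N$, so it lies in $N\vt B(\Hc_s)$. Equivariance of $J$ gives $\delta_{\pi_s}(w_g)W_s=W_s(w_g\otimes\pi_s(g))$.

\underline{\textbf{Step 3.}} It remains to show that $W_s$ is onto. On $\Bc_{\pi_s}$ the diagonal copy of $\Gamma$ acts as $\pi_s$ on the generating subspace $1\otimes\Hc_s$, and by a tempered representation on its complement. By Lemma \ref{poin}(b), the bimodule $\Bc_{\pi_s}$ is therefore irreducible and not tempered.

Use \eqref{double} and identify its second factor with $\ell^2\Lambda$. The projection $W_sW_s^*$ commutes with the left action of $A$ and with the right actions on the two factors separately. So it commutes with the representation $\Bc_{\pi_s}\otimes(\mathrm{conj}\boxtimes1)$ of $\Lambda\times\Lambda$. By Lemma \ref{ao}(b) and \eqref{fell}, this is the sum of $\Bc_{\pi_s}\otimes\delta_e$ and a tempered representation. Hence $W_sW_s^*$ is a scalar on $\Bc_{\pi_s}\otimes\delta_e$. The right translates of this subspace span, so $W_sW_s^*=1$.
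\end{proof}

\section{$C^*$-super-rigidity}\label{sec:rigid}
\subsection{Setting}
Let $\mathcal M=B(\ell^2\Gamma)\vt M$, and let $R_g\in\mathcal M$ be the right translation $u_h\mapsto u_{hg^{-1}}$ on the first factor. The elements of $\mathcal M$ commuting with all $R_g$ form $N$. Put
\[V_s=\Pi_{\pi_s}^*W_s\in\mathcal M\vt B(\Hc_s).\]
We have $R_g\Pi_\pi R_g^*=\Pi_\pi\pi(g)$. Together with Theorem \ref{dyn}(b), this gives
\begin{equation}\label{equiv}w_gV_sw_g^*=V_s\pi_s(g),\qquad R_gV_sR_g^*=\pi_s(g)^{-1}V_s.\end{equation}
Write $V_s\times V_t=(V_s)_{12}(V_t)_{13}\in\mathcal M\vt B(\Hc_s\otimes\Hc_t)$. It satisfies \eqref{equiv} for $\pi_s\otimes\pi_t$.

\begin{lem}\label{mult}
If $s+t<d/2$, then $\iota_{s,t}V_{s+t}$ and $(V_s\times V_t)\iota_{s,t}$ agree up to a scalar of modulus one.
\end{lem}
\begin{proof}
By \eqref{equiv}, the isometry $Z=(V_s\times V_t)^*\iota_{s,t}V_{s+t}$ commutes with the $R_g$, so its entries lie in $N$. Also $\xi\mapsto Z(1\otimes\xi)$ intertwines $\pi_{s+t}$ with $\Ad w\otimes\pi_s\otimes\pi_t$. Its component in $(L^2N\ominus\Cb)\otimes\Hc_s\otimes\Hc_t$ vanishes, by Lemmas \ref{hat}(a) and \ref{poin}(b). So the entries of $Z$ are scalars, and Lemma \ref{poin}(c) applies.
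\end{proof}

\subsection{Recovering the flip}
From now on $s=1/2$. For $0<z<s$ consider the contraction
\[T_z=(\iota_{s,z}^*\otimes1)(1\otimes\iota_{z,s-z}):\Hc_s\otimes\Hc_s\to\Hc_{s+z}\otimes\Hc_{s-z}.\]

\begin{prop}\label{flip}
A bounded operator on $\Hc_s\otimes\Hc_s$ that commutes with all $T_z^*T_z$ commutes with the flip $\Sigma(\xi\otimes\eta)=\eta\otimes\xi$.
\end{prop}

The family $T_z^*T_z$ is modelled on the conformal $R$-matrices of \cite{CDI}. This suggests letting $z$ tend to infinity in the imaginary direction.

\begin{proof}
\underline{\textbf{Step 1.}} We work in $L^2(\nu_s\otimes\nu_s)$. For $f$ in this space and $q\in\Rb^d$, put $f_q(x)=|x|^{2s-d}f(x,q-x)$. Then
\[\|f\|^2=c(s)^2\iint|f_q(x)|^2\varpi_q(x)\,dx\,dq,\qquad\varpi_q(x)=\big(|q-x|/|x|\big)^{2s-d},\]
and $(T_zf)(y,q-y)=c(s)\,(\nu_z*f_q)(y)/\nu_{s+z}(y)$. Define $Q_z$ by
\begin{equation}\label{Q}
\ip{Q_zf}{f'}=\iint(k_z*f_q)(y)\,(k_z*\overline{f'_q})(y)\,m_{z,q}(y)\,dy\,dq,
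\end{equation}
where $m_{z,q}(y)=|q-y|^{2s-2z-d}|y|^{d-2s-2z}$. For real $z$,
\[T_z^*T_z=\frac{c(s)^2c(z)^2c(s-z)}{c(s+z)}\,Q_z.\]
In particular $\|Q_\beta\|\le C\beta^{-2}$ for small $\beta>0$. For complex $z$ with $\beta=\operatorname{Re}z\in(0,s)$, the integral \eqref{Q} is dominated by $\ip{Q_\beta|f|}{|f'|}$. So $Q_z$ is a holomorphic family of bounded operators on this strip, and $Q_z^*=Q_{\bar z}$.

Call $f$ a \emph{test vector} if $(x,q)\mapsto f_q(x)$ is smooth and compactly supported. These are dense. Put $z=\beta+it$ with $\beta=1/|t|$. We will show that for every test vector
\begin{equation}\label{limit}|t|^dQ_zf\longrightarrow\pi^dc(s)^{-2}\,\Sigma f\quad\text{weakly as }t\to\pm\infty.\end{equation}
This suffices. An operator $Y$ as in the statement commutes with every $Q_z$, by analytic continuation. Then we pass to the limit in $|t|^d\ip{YQ_zf}{f'}=|t|^d\ip{Yf}{Q_{\bar z}f'}$.

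\underline{\textbf{Step 2.}} Let $f,f'$ be test vectors supported in $|x|,|q|\le R$, with $R\ge1$. Put $u=k_z*f_q$ and $u'=k_z*\overline{f'_q}$. Integrate by parts $j$ times, using $\Delta k_{z+1}=2z(2z+2-d)k_z$. For each multi-index $\gamma$ we get
\begin{equation}\label{parts}
\begin{aligned}
|\partial^\gamma u(y)|&\le C|y|^{2\beta-d}(|y|/|t|)^{2j}&&(|y|\ge2R,\ j\ge0),\\
|u(y)|&\le C|t|^{-2j}&&(|y|\le4R,\ j\ge1),
\end{aligned}
\end{equation}
with $C$ independent of $q$ and of large $|t|$. The same holds for $u'$.

So the region $|y|\le2R$ is negligible in $|t|^d\ip{Q_zf}{f'}$. On the rest, substitute $y=t\eta/|\eta|^2$, so that $|t|^ddy=|y|^{2d}d\eta$. The integrand becomes
\[\big(|y|^{d-2z}u(y)\big)\big(|y|^{d-2z}u'(y)\big)\big(|q-y|/|y|\big)^{2s-2z-d}.\]
By \eqref{parts} it is at most $C\min(1,|\eta|^{-2j})$. We have $|y-x|^2/|y|^2=1-2x\cdot\eta/t+|x|^2|\eta|^2/t^2$, whose power $z-d/2$ tends to $e^{-2ix\cdot\eta}$. Dominated convergence gives
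\[|t|^d\ip{Q_zf}{f'}\to\iint\widehat{f_q}(2\eta)\,\widehat{\overline{f'_q}}(2\eta)\,e^{2iq\cdot\eta}d\eta\,dq=\pi^d\iint f_q(x)\overline{f'_q(q-x)}\,dx\,dq.\]
The right side is $\pi^dc(s)^{-2}\ip{\Sigma f}{f'}$.

\underline{\textbf{Step 3.}} To obtain \eqref{limit} we must still bound $|t|^d\|Q_zf\|$. Using a fixed smooth cutoff, split $m_{z,q}u=v_0+v_1$, with $v_0$ supported in $|y|\le4R$ and $v_1$ in $|y|\ge3R$.

Choose a test vector $f^0\ge0$ with $f^0_q(x)\ge1$ for $|x|,|q|\le R$. Then $k_\beta*f^0_q\ge c$ for $|y|\le4R$ and $|q|\le R$. By \eqref{parts}, the contribution of $v_0$ to \eqref{Q} is at most
\[C|t|^{-2j}\ip{Q_\beta f^0}{|f'|}\le C|t|^{2-2j}\|f'\|.\]

For $|y|\ge2R$ we have $|\partial^\gamma m_{z,q}|\le C|y|^{-4\beta}(|t|/|y|)^{|\gamma|}$. With \eqref{parts} this gives $|\partial^\gamma v_1(y)|\le C_\gamma(|t|+|y|)^{-d}$. Hence
\[\|\partial^\gamma v_1\|_2\le C|t|^{-d/2},\qquad\|\partial^\gamma v_1\|_{4/3}\le C|t|^{-d/4}.\]
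The contribution of $v_1$ to \eqref{Q} is $\iint h_q\overline{f'_q}\,dx\,dq$, where $\widehat{h_q}(\xi)=c(z)^{-1}|\xi|^{-2z}\widehat{v_1}(\xi)$. By Stirling's formula, $|c(z)|^{-1}\le C|t|^{-d/2}$. On $|\xi|\ge1/|t|$ the factor $|\xi|^{-2\beta}$ is bounded, and we use Plancherel's theorem. On $|\xi|\le1/|t|$ it has $L^4$ norm at most $C|t|^{-d/4}$, and we use the H\"older and Hausdorff--Young inequalities. This gives $\|\partial^\gamma h_q\|_2\le C_\gamma|t|^{-d}$ for all $\gamma$, and so $\|h_q\|_\infty\le C|t|^{-d}$ as well.

Finally $h_q=0$ unless $|q|\le R$, and then $1/\varpi_q(x)\le C(1+|x|^{2s-d}1_{|x|\le1})$. Therefore $\iint|h_q|^2\varpi_q^{-1}\le C|t|^{-2d}$. So $v_1$ contributes at most $C|t|^{-d}\|f'\|$. The constants in this step depend only on $f$, which proves the bound.
\end{proof}

\subsection{Reconstructing the group}
\begin{proof}[Proof of Theorem \ref{main}]
\underline{\textbf{Step 1.}} Write $V=V_s$. By Lemma \ref{mult} and unitarity, $T_z(V\times V)$ and $(V_{s+z}\times V_{s-z})T_z$ agree up to a scalar of modulus one. So $V\times V$ commutes with $T_z^*T_z$. Proposition \ref{flip}, applied to its slices, gives $V_{12}V_{13}=V_{13}V_{12}$. Then $V_{12}$ also commutes with $V_{13}^*=V_{13}^{-1}$. Thus the entries of $V$ generate an \emph{abelian} von Neumann algebra $\Ac\subset\mathcal M$. By \eqref{equiv}, it is normalized by all $w_g$ and $R_g$.

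\underline{\textbf{Step 2.}} Write $\Ac=L^\infty(Y)$, with the nonsingular action of $\Gamma$ given by $\Ad R$. Then $V$ is a measurable map from $Y$ to the unitary group of $\Hc_s$, with $V(gy)=\pi_s(g)V(y)$. Applying it to a unit vector gives an equivariant map from $Y$ to the unit sphere of $\Hc_s$.

The coefficients of $\pi_s$ vanish at infinity and $\Gamma$ is torsion-free. So each unit vector has a neighbourhood disjoint from its nontrivial translates, and the sphere has a Borel fundamental domain. Its preimage gives a projection $p\in\Ac$ with $\sum_gR_gpR_g^*=1$. Taking a diagonal entry of this identity gives $(\operatorname{Tr}\otimes\tau)(p)=1$.

Since $\mathcal M$ is a factor, there is a partial isometry $v\in\mathcal M$ from $e_e\otimes1$ to $p$. The unitary $U=\sum_gR_gvR_g^*$ commutes with the $R_g$, so it lies in $N$. The abelian algebra $U^*\Ac U$ contains every $e_h\otimes1$ and is normalized by the $R_g$. Hence
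\[U^*\Ac U=\ell^\infty\Gamma\vt\Ac_0\]
for an abelian von Neumann subalgebra $\Ac_0\subset M$.

The unitary $U^*w_gU=\sum_hu_h\otimes y_h$ normalizes this algebra. Conjugating $e_e\otimes a$ by it, for $a\in\Ac_0$, gives the matrix $(y_hay_k^*)_{h,k}$. So $y_hay_k^*$ vanishes for $h\ne k$ and lies in $\Ac_0$ for $h=k$. The same holds for $y_h^*ay_k$. Taking $a=1$, we see that the $y_h$ are partial isometries whose initial and final projections form two partitions of unity in $\Ac_0$. Thus $y=\sum_hy_h$ is a unitary normalizing $\Ac_0$, and $y_h\in\Ac_0y$.

\underline{\textbf{Step 3.}} Suppose that $\Ac_0$ is diffuse. By Theorem \ref{facts}(c), its normalizer generates an amenable algebra $M_0$. By Step 2, $U^*\Theta(M)U\subset M\vt M_0$. There is a conditional expectation from $M\vt B(L^2M)$ onto $M\vt M_0$. Composing it with the trace and conjugating by $U$ gives a state invariant under every $\Ad(v_\lambda\otimes v_\lambda)$. Its restriction to $1\otimes\ell^\infty\Lambda$ is an invariant mean. This is impossible, because $L\Lambda=L\Gamma$ is not amenable.

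So $\Ac_0$ has a minimal projection. The algebra $U(1\otimes\Ac_0)U^*=\Ac\cap N$ is normalized by the $w_g$, and a minimal projection in it has a finite orbit because the trace is finite. A tempered representation of $\Gamma$ has no nonzero vector with finite orbit. Lemma \ref{hat}(a) therefore gives $\Ac_0=\Cb$. By Step 2, each $U^*w_gU$ is an elementary tensor $x_g$ of two unitaries of $M$.

\underline{\textbf{Step 4.}} Let $H(g)=\max_\lambda|\ip{u_g}{v_\lambda}|$. For $a,a'\in M$,
\[|\tau(w_g(a\otimes a'))|=\Big|\sum_\lambda\ip{u_g}{v_\lambda}\tau(v_\lambda a)\tau(v_\lambda a')\Big|\le H(g)\|a\|_2\|a'\|_2.\]
By Kaplansky's theorem, choose a finite sum of elementary tensors $U_0$ with $\|U_0\|\le1$ and $\|U-U_0\|_2<1/4$. Since $\tau(w_gUx_g^*U^*)=1$,
\[\tfrac12\le|\tau(w_gU_0x_g^*U_0^*)|\le CH(g),\]
where $C$ depends only on $U_0$. Theorem \ref{facts}(d) completes the proof.
\end{proof}

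\section{Other applications}\label{sec:other}
We end with two direct consequences of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{mostow}]
Theorem \ref{main} gives $\pi_1X\cong\pi_1X'$. The manifolds are closed and aspherical, so they have the same dimension. By Mostow's theorem they are isometric.
\end{proof}

Every automorphism of $C^*_r\Gamma$ preserves the trace, so it extends to $L\Gamma$. Up to inner automorphisms of $L\Gamma$, only the geometric ones occur.

\begin{coro}
Let $X=\Gamma\backslash\Hb^n$ with $n\ge4$. The image of $\operatorname{Aut}(C^*_r\Gamma)$ in $\operatorname{Out}(L\Gamma)$ is isomorphic to $\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\operatorname{Isom}(X)$.
\end{coro}
\begin{proof}
By Theorem \ref{main}, $\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\operatorname{Out}(\Gamma)$ maps onto the image. By Mostow's theorem, $\operatorname{Out}(\Gamma)=\operatorname{Isom}(X)$. Suppose $wu_gw^*=\chi(g)u_{\alpha(g)}$ for a unitary $w=\sum_hc_hu_h$. Then $|c_{\alpha(g)hg^{-1}}|=|c_h|$. If $c_h\ne0$, it follows that $\alpha$ is conjugation by $h$ on a subgroup of finite index. Such subgroups have trivial centralizer, so there is only one such $h$. Hence $\alpha$ is inner and $\chi=1$.
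\end{proof}

\end{document}
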